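\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb A}\def\C{\mathbb C}\def\F{\mathbb F}\def\Q{\mathbb Q}
\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}
\def\GSp{\mathrm{GSp}}\def\PGL{\mathrm{PGL}}
\def\back{\backslash}
\def\Sie{\mathfrak S}
\def\hgt{\operatorname{ht}}
\def\spc{\operatorname{sp}}
\def\re{\operatorname{Re}}

\title[The sixth moment of spinor $L$-functions]{A theta lift approach to the sixth moment on $\GSp_4$ and to higher moments on $\SO_{2n+1}$}
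\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moments of $L$-functions are among the main intended applications of the Kuznetsov formula on $\GSp_4$. We prove the conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith for the harmonically weighted sixth moment of spinor $L$-functions of generic paramodular newforms, of prime level $q$ and of fixed, sufficiently regular weight. More generally, we evaluate the $(2n+2)$-th moment on $\SO_{2n+1}$ for every $n\ge2$, with error $O(q^{-n/2+7/64})$. The proof realises these moments as Fourier coefficients of a single function on $\SL_2(\Z)\back\SL_2(\R)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this work is the sixth moment of spinor $L$-functions on $\GSp_4$, and its analogue on the odd orthogonal groups of arbitrary rank. To put the result in context, we begin with $\SO_3=\PGL_2$.

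Weight the classical newforms of prime level $q$ by the square of their first Fourier coefficient. The conjectures of Keating and Snaith \cite{KS} and of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predict that the $k$-th moment of their central values is, up to a power saving, a polynomial in $\log q$ of degree $k(k-1)/2$. For $k\le2$ the asymptotic behaviour comes from the diagonal term of the Petersson formula \cite{Duke}. The fourth moment is much harder, because the Kloosterman sums contribute to the main term. It was evaluated by Kowalski, Michel and VanderKam \cite{KMV}, and Blomer and Khan \cite{BK} later found an exact reciprocity formula for it.

Comtat \cite{Com21} and Man \cite{Man} developed Kuznetsov formulae for the generic spectrum of $\GSp_4$ and $\mathrm{Sp}_4$, and moments of $L$-functions are one of the applications proposed in \cite{Com21}. These formulae have since given equidistribution of Satake parameters \cite{Com24} and upper bounds for second moments \cite{Man,CLM}. For holomorphic Siegel forms one can use Kitaoka's formula instead, whose weights contain two central values. With those weights, Blomer \cite{Blo} evaluated the second moment of the spinor $L$-function, and Blomer and Das \cite{BD} the first moment of the standard $L$-function.

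Let $\mathcal F(q)$ be the set of generic cuspidal representations of $\mathrm{PGSp}_4$ of prime paramodular level $q$ whose Archimedean component is a fixed, sufficiently regular discrete series. Let $\omega_\pi$ be the weight of $\pi$ in the Kuznetsov formula. We shall prove that
\begin{equation}\label{sixth}
\sum_{\pi\in\mathcal F(q)}\omega_\pi L(\tfrac12,\pi)^6=P(\log q)+O(q^{-57/64}),
\end{equation}
where $P$ is the polynomial of degree $15$ predicted in \cite{CFKRS}. Since $\mathrm{PGSp}_4=\SO_5$, this is the case $n=2$ of a formula for the $(2n+2)$-th moment on $\SO_{2n+1}$. That moment is the counterpart in rank $n$ of the fourth moment on $\PGL_2$. The level group has covolume about $q^n$ and our error term is $O(q^{-n/2+7/64})$. It misses square-root cancellation only by the exponent towards the Ramanujan conjecture for $\GL_2$.

The usual approach would insert an approximate functional equation into the Kuznetsov formula. In rank $n$ one would then have to extract $2^{2n+1}$ main terms, most of them from sums of generalised Kloosterman sums. We use the Kuznetsov formula only where the Euler products converge, and there its identity term suffices. The passage to the centre has three steps.

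First, the moment is the spectral expansion of a period of the product of two Eisenstein series on $\SO_{2n+2}$. The period is taken over the stabiliser of a lattice vector of norm $q$, and the Eisenstein series do not depend on $q$. Second, these periods are Fourier coefficients of a theta lift to $\SL_2$. The product of the two Eisenstein series is not integrable, but we construct a vector-valued Schwartz function for which the lift converges. Its expansion at the cusp shows that the moment is a finite combination of powers of $q$, up to an error controlled by the Hecke operator $T_q$ on $\SL_2(\Z)\back\SL_2(\R)$. Third, the moment has more symmetries than the period, since its $2n+2$ shifts can be permuted freely. These symmetries eliminate the unwanted powers of $q$ and permute the others transitively. Only one coefficient remains, and the Kuznetsov formula computes it.

Let us indicate where these ideas come from. The integral representation is that of Gelbart, Piatetski-Shapiro and Rallis \cite{GPSR} and Soudry \cite{Sou}. Cheng \cite{Che} studied the corresponding local integrals of paramodular vectors for twists by $\GL_r$ with $r\le n$, whereas we need $r=n+1$. That periods are Fourier coefficients of theta lifts is a classical principle \cite{Shi,KM}. Our treatment of divergent integrals is modelled on \cite{Zag,JLR,MV}. Moments are studied through periods in \cite{MV,JN}, and through equidistribution of orthogonal periods in \cite{NV}. The closest result in higher rank that we know of is due to Dobrowolski, Jana and Nunes \cite{DJN}. They evaluate a second moment on $\GL_n\times\GL_n$ with one fixed cuspidal factor, and there too the error term is governed by the spectrum of $\GL_2$.

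The main result is Theorem~\ref{main}, which includes shifts. Corollary~\ref{lower} deduces the Keating--Snaith asymptotic for every $k\le 2n+2$, without a power saving when $k<2n+2$. The weight must be large in terms of $n$, and we do not make this threshold explicit. No subconvexity bound follows, as that would require a moment of order at least $4n$.

\section{Generalities}

Throughout, $n\ge2$ is fixed, $m=n+1$, $q$ is an odd prime, $\theta=7/64$ and $e(x)=e^{2\pi ix}$.

\subsection{The groups}
Let $V_\Z$ be the lattice with basis $e_1,\dots,e_m,f_1,\dots,f_m$ and quadratic form $Q(\sum a_ie_i+b_if_i)=\sum a_ib_i$. Put $V=V_\Z\otimes\Q$, $G=\SO(V)$ and $\Gamma=G(\Z)$. Let $K_\infty\subset G(\R)$ be the stabiliser of the Euclidean norm for which this basis is orthonormal. We write
\[
X_j=\langle e_1,\dots,e_j\rangle,\qquad X_m'=\langle e_1,\dots,e_n,f_m\rangle .
\]
Let $B=TN_0$ be the Borel subgroup stabilising these spaces, with $T$ diagonal.

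For $N\ge1$ put $x_N=Ne_m+f_m$. The stabiliser $H$ of $x_1$ is the split group $\SO_{2n+1}$. It has maximal torus $T_H=T\cap H$ and maximal unipotent subgroup $U=N_0\cap H$. Let $(u_{ij})$ be the matrix of $u\in N_0(\A)$ on $X_m$. We define $\psi(u)$ to be the value of the standard character of $\A/\Q$ at $u_{12}+\dots+u_{nm}$. Its restriction to $U$ is generic.

For $\lambda\in\Z^m$ let $p^\lambda\in T(\Q_p)$ multiply $e_i$ by $p^{\lambda_i}$. We embed $\Z^n$ in $\Z^m$ by adding a zero, and $1_S$ denotes the indicator vector of a set $S$. The modulus characters are given by
\[
\delta_G^{1/2}(p^\lambda)=p^{-\sum(m-i)\lambda_i},\qquad \delta_H^{1/2}(p^\lambda)=p^{-\sum(n-i+\frac12)\lambda_i}.
\]

\subsection{Compact subgroups}\label{compact}
Let $d_N$ be the similitude multiplying each $e_i$ by $N$ and fixing each $f_i$. Put $\tilde d_N=d_N/\sqrt N\in G(\R)$. The \textbf{paramodular group} of level $N$ is
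\[
K(N)=H(\A_{fin})\cap d_N^{-1}G(\hat\Z)d_N,\qquad \Gamma_N=H(\Q)\cap K(N).
\]
The stabiliser of $x_N=d_Nx_1$ in $\Gamma$ is $\tilde d_N\Gamma_N\tilde d_N^{-1}$. By Eichler's criterion, every primitive vector with $Q(x)=N$ lies in $\Gamma x_N$. Since $K(N)\supset T_H(\hat\Z)$, strong approximation gives $H(\A)=H(\Q)H(\R)K(N)$.

We fix a Haar measure on $H(\R)$, and give volume one to $K(q)$, $U(\hat\Z)$ and $U(\Q)\back U(\A)$. In $U(\Q_q)\cap K(q)$, the root coordinates which act trivially on $X_m$ range over $q^{-1}\Z_q$, and the others over $\Z_q$. This group therefore has volume
\[
V_q=q^{n(n-1)/2}.
\]

Let $K_0$ and $K_1$ be the components at $q$ of $K(1)$ and $K(q)$. Let $K^+\subset H(\Q_q)$ be the stabiliser of the lattice spanned by $q(e_m-f_m)$ and by the $e_i,qf_i$ with $i\le n$. Reducing the form $Q/q$ modulo $q$ and dividing by its radical, we obtain a surjection $K^+\to\mathrm O_{2n}(\F_q)$. The preimage of $\SO_{2n}(\F_q)$ is $K_1$. The stabiliser of the Lagrangian spanned by the $qf_i$ is $K^+\cap K_0$.

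For $i\le n$ let $\iota_i\in K^+$ exchange $e_i$ with $qf_i$ and $e_m$ with $f_m$, and fix the other basis vectors. Then $\iota_S=\prod_{i\in S}\iota_i$ lies in $q^{-1_S}K_0$. The Iwasawa decomposition for the special subgroup $K^+$ reads
\begin{equation}\label{iwasawa}
H(\Q_q)=\coprod_{\lambda\in\Z^n}\bigl(Uq^\lambda K_1\sqcup Uq^\lambda\iota_nK_1\bigr).
\end{equation}
The Bruhat decomposition of the set of Lagrangians gives
\begin{equation}\label{bruhat}
K^+=\coprod_{S\subset\{1,\dots,n\}}\ \coprod_{u\in U_S}u\,\iota_S\,(K^+\cap K_0),
\end{equation}
where $U_S\subset U(\Q_q)\cap K_1$ has $q^{\sum_{i\notin S}(n-i)}$ elements.

\subsection{Parabolic subgroups and Siegel sets}
The maximal standard parabolic subgroups of $G$ are the stabilisers $P_X$ of the spaces in
\[
\mathcal X=\{X_1,\dots,X_{m-2},X_m,X_m'\}.
\]
For $X\in\mathcal X\cup\{X_{m-1}\}$ let $N_X$ be the unipotent radical of $P_X$. Let $a_X(\tau)\in T(\R)$ multiply the basis vectors in $X$ by $\tau$, their duals by $\tau^{-1}$, and fix the others. The Iwasawa decomposition and the Haar measure take the form
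\[
g=u\prod_{X\in\mathcal X}a_X(\tau_X)\,k,\qquad dg=du\prod_{X}\tau_X^{-\varrho_X}\frac{d\tau_X}{\tau_X}\,dk .
\]
We put $\hgt(g)=\prod_X\tau_X$. For a small $c_0>0$ let $\Sie$ be the set where all $\tau_X\ge c_0$, taken modulo $B(\Z)$.

\begin{remark}\label{convention}
Some of our functions will have only finitely many derivatives. We use the words \emph{smooth}, \emph{Schwartz} and \emph{rapidly decreasing} to mean that the property holds up to an order which is as large as the argument requires. An estimate with decay exponent $A$ will use a number of derivatives bounded in terms of $n$ and $A$. The exponents $C$ of moderate growth will not depend on the number of derivatives. Finally, $A$ will be chosen in terms of $n$ alone. Thus the order required depends only on $n$.
\end{remark}

Call a smooth function on $\Sie$ \textbf{flat} if it is bounded with its right derivatives and if, for each $X\in\mathcal X$, it is left invariant under $N_X(\R)$ and $a_X(\tau)$ in a region $\tau_X\gg1$. Right derivatives of flat functions are flat.

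We recall three facts from reduction theory \cite{Bor}. For $g\in\Sie$, boundedly many $\gamma\in B(\Z)\back\Gamma$ satisfy $\gamma g\in\Sie$. For these, $\tau_X(\gamma g)\asymp\tau_X(g)$. If $\tau_X(g)$ is large, they all lie in $P_X$. Now let $\beta_0=\prod_X\chi_0(\tau_X)$, where $\chi_0\ge0$ is smooth, vanishes below $c_0$ and equals $1$ above $2c_0$. It follows that
\[
\beta(g)=\beta_0(g)\Big/\sum_{\gamma\in B(\Z)\back\Gamma}\beta_0(\gamma g)
\]
is flat. Moreover $\int_{\Gamma\back G(\R)}F=\int_\Sie\beta F$ for integrable $F$.

\begin{definition}
Let $\Lambda_X\subset\C$ be finite sets. A function on $\Sie$, with values in a Banach space, is \textbf{controlled with exponents} $(\Lambda_X)_{X\in\mathcal X}$ if it is a finite sum of terms
\[
\prod_{X\in I}\tau_X^{\lambda_X}\cdot R\bigl(u,(\tau_X)_{X\notin I},k\bigr),\qquad I\subset\mathcal X,\quad\lambda_X\in\Lambda_X,
\]
where $R$ is bounded and is rapidly decreasing in the $\tau_X$ with $X\notin I$.
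\end{definition}

A product of controlled functions is controlled, and the exponents add.

\begin{lemma}\label{controlled}
\begin{enumerate}
\item Let $F$ be smooth and of uniform moderate growth on $\Sie$. Suppose that, for each $X\in\mathcal X$, its constant term along $N_X$ is a sum of eigenfunctions of left translation by $a_X(\tau)$, with eigenvalues $\tau^\lambda$, $\lambda\in\Lambda_X$. Then $F$ is controlled with exponents $(\Lambda_X)$.
\item Let $F$ be controlled with exponents $(\Lambda_X)$ and let $b$ be flat. Then $\int_\Sie bF\hgt^{-z}$ converges for $\re z$ large. It is a finite sum of terms
\[
h(z)\prod_{X\in I}(z+\varrho_X-\lambda_X)^{-1},\qquad I\subset\mathcal X,\quad\lambda_X\in\Lambda_X,
\]
with $h$ holomorphic in $\re z>-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constant term operators $\Pi_X$ are commuting projections, given by averages over $N_0(\Z)\back N_0(\R)$. Hence
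\[
F=\sum_{I\subset\mathcal X}\ \prod_{X\in I}\Pi_X\prod_{X\notin I}(1-\Pi_X)F .
\]
By hypothesis, the term indexed by $I$ depends on each $\tau_X$, $X\in I$, through the powers $\tau_X^\lambda$. For $X\notin I$ it is $O(\hgt^C\tau_X^{-A})$, because $(1-\Pi_X)F$ is \cite[Lemma I.2.10]{MW}. Applying this to the largest such $\tau_X$ proves (1).

For (2), split the integral over each $\tau_X$, $X\in I$, at a point beyond which $b$ is independent of $\tau_X$. Then integrate the pure powers over the unbounded ranges.
\end{proof}

The proof is uniform in parameters, and preserves holomorphic dependence on them, as long as the elements of each $\Lambda_X$ stay separated.

\section{Representations}

\subsection{The Archimedean representation}
Let $\pi_\infty$ be the generic discrete series of $H(\R)$ with infinitesimal character $\kappa_1>\dots>\kappa_n>0$, where $\kappa_i\in\frac12+\Z$. Its $L$-factor is $\prod_i\Gamma_\C(s+\kappa_i)$. Fix a unit vector $v_\infty$ in its minimal $K$-type. Let $f_\infty(h)$ be $\langle v_\infty,\pi_\infty(h)v_\infty\rangle$ multiplied by the formal degree.

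\begin{assumption}\label{regular}
The numbers $\kappa_i-\kappa_{i+1}$ and $\kappa_n$ are sufficiently large in terms of $n$.
\end{assumption}

By the theorem of Trombi and Varadarajan \cite{TV}, this ensures that
\begin{equation}\label{decay}
f_\infty(h)\ll\|h\|^{-A_0},
\end{equation}
with $A_0$ as large as we wish in terms of $n$. From now on, implied constants may depend on $n$ and $\pi_\infty$.

The operator $R(f_\infty)$ is the orthogonal projection of $L^2(\Gamma_N\back H(\R))$ onto the space of images of $v_\infty$ under intertwining maps from $\pi_\infty$. This is a finite-dimensional space of automorphic forms. They are cuspidal, because $\pi_\infty$ is tempered \cite{Wal84}. If $\mathcal B(N)$ is an orthonormal basis, then
\begin{equation}\label{kernel}
\sum_{\gamma\in\Gamma_N}f_\infty(h^{-1}\gamma h')=\sum_{\phi\in\mathcal B(N)}\phi(h)\overline{\phi(h')}.
\end{equation}
Integrating this identity and using \eqref{decay}, we see that
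\begin{equation}\label{projection}
R(f_\infty)F=\sum_{\phi\in\mathcal B(N)}\langle F,\phi\rangle\phi
\end{equation}
for every continuous $F$ on $\Gamma_N\back H(\R)$ with $F(h)\ll\|h\|^C$.

By the Whittaker--Plancherel theorem \cite[Ch.~15]{Wal92}, the vector $v_\infty$ has a non-zero Whittaker function $W_\infty$ normalised by
\begin{equation}\label{Winf}
\int_{U(\R)}f_\infty(h^{-1}uh')\psi(u)\,du=W_\infty(h)\overline{W_\infty(h')}.
\end{equation}
For $\phi\in\mathcal B(q)$ we define the \textbf{first Whittaker coefficient} $\rho(\phi)$ and the \textbf{harmonic weight} $\omega_\phi$ by
\[
\int_{U(\Q)\back U(\A)}\phi(uh)\overline{\psi(u)}\,du=\rho(\phi)W_\infty(h)\quad(h\in H(\R)),\qquad \omega_\phi=\frac{|\rho(\phi)|^2}{V_q}.
\]

\subsection{Paramodular vectors}
For $\alpha\in(\C^\times)^n$ let $I(\alpha)$ be the unramified principal series of $H(\Q_q)$. Let $\spc_\lambda$ be the character of $\mathrm{Sp}_{2n}(\C)$ of highest weight $\lambda$, and put $\spc_\lambda=0$ if $\lambda$ is not dominant. The Jacquet functional on $I(\alpha)$ is holomorphic in $\alpha$ and never zero. By \cite{CS}, it attaches to the normalised spherical vector $v_0$ the Whittaker function $c(\alpha)W_0$, where
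\[
W_0(q^\lambda)=\delta_H^{1/2}(q^\lambda)\spc_\lambda(\alpha),\qquad
c(\alpha)=\prod_{i<j}\Bigl(1-\frac{\alpha_i\alpha_j}q\Bigr)\Bigl(1-\frac{\alpha_i}{q\alpha_j}\Bigr)\prod_i\Bigl(1-\frac{\alpha_i^2}q\Bigr).
\]

We view a sign $\eta=\pm1$ as a character of $K^+/K_1$, and we set
\[
z_\eta=\eta\sqrt q,\qquad \mathrm{Tr}_\eta=\sum_{k\in K^+/(K^+\cap K_0)}\eta(k)k,\qquad W_\eta=V_q^{-1}\,\mathrm{Tr}_\eta W_0 .
\]
Then $W_\eta(q^\lambda)$ vanishes unless $\lambda$ is dominant. For dominant $\lambda$, \eqref{bruhat} gives
\begin{equation}\label{Weta}
W_\eta(q^\lambda)=\delta_H^{1/2}(q^\lambda)\sum_Sz_\eta^{|S|}\spc_{\lambda-1_S}(\alpha).
\end{equation}
In particular $W_\eta(1)=1$.

\begin{lemma}\label{local}
Let $\pi_q$ be an irreducible generic representation with a non-zero $K_1$-fixed vector. It is a constituent of some $I(\alpha)$, and one of the following holds.
\begin{enumerate}
\item It is unramified, and its $K_1$-fixed Whittaker functions are spanned by $W_+$ and $W_-$.
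\item It has conductor $q$, its $K_1$-fixed Whittaker functions are the multiples of a single $W_\eta$, and
\[
L(s,\pi_q)=(1+z_\eta q^{-s})\prod_{i\le n}(1-\alpha_iq^{-s})^{-1}(1-\alpha_i^{-1}q^{-s})^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim holds because $K_1$ contains an Iwahori subgroup. By \eqref{iwasawa}, the space $I(\alpha)^{K_1}$ has a basis $v_+,v_-$, where $v_\eta(1)=1$ and $K^+$ acts on $v_\eta$ by $\eta$. Evaluating at the identity with \eqref{bruhat}, we find
\[
\mathrm{Tr}_\eta v_0=V_q\prod_i(1+z_\eta/\alpha_i)\,v_\eta .
\]
So the Whittaker function of $v_\eta$ is $c_\eta(\alpha)W_\eta$, where
\[
c_\eta(\alpha)=\prod_{i<j}\Bigl(1-\frac{\alpha_i\alpha_j}q\Bigr)\Bigl(1-\frac{\alpha_i}{q\alpha_j}\Bigr)\prod_i\frac{\alpha_i}{z_\eta}\Bigl(1-\frac{\alpha_i}{z_\eta}\Bigr).
\]
This holds for $\alpha$ in general position, and hence for all $\alpha$.

We claim that the constituent containing $v_\eta$ is generic if and only if $c_\eta$ vanishes nowhere on the Weyl orbit of $\alpha$. If it is generic, then the Jacquet functional is non-zero on the subrepresentation of each $I(w\alpha)$ generated by $v_\eta$. Conversely, the constituent embeds in some $I(w\alpha)$, and it is generic if $c_\eta(w\alpha)\neq0$. The same criterion holds for $v_0$ and $c$.

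Recall that $I(\alpha)$ has exactly one generic constituent. If $c$ vanishes nowhere on the orbit, neither does $c_\pm$, and we are in case (1). Otherwise choose $\eta$ such that $c_\eta$ vanishes nowhere on the orbit. After conjugation we then have $\alpha_n=-z_\eta$. Thus $c_{-\eta}(\alpha)=0$. Also $\alpha_n/\alpha_n^{-1}$ is the only ratio of two of the numbers $\alpha_i^{\pm1}$ which equals $q$. The transfer of $\pi_q$ to $\GL_{2n}$ is the generic representation with this cuspidal support \cite[\S7]{CKPSS}. It is therefore induced from an unramified twist of the Steinberg representation of $\GL_2$ and from $2n-2$ unramified characters. This gives (2).
\end{proof}

\subsection{The family}
Let $\mathcal F(q)$ be the set of irreducible representations in the generic cuspidal spectrum of $H$ which have Archimedean component $\pi_\infty$, have a non-zero $K(q)$-fixed vector, and are ramified at $q$. By Lemma~\ref{local} we may choose $\mathcal B(q)$ to consist of
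\begin{itemize}
\item forms whose Whittaker function vanishes identically,
\item one newform $\phi$ for each $\pi\in\mathcal F(q)$, for which we put $\omega_\pi=\omega_\phi$,
\item the normalised oldforms $\mathrm{Tr}_\pm\phi_0$, where $\phi_0$ runs over a fixed finite set of generic eigenforms of level one.
\end{itemize}

\begin{remark}
For $n=2$, $L(s,\pi)$ is the spinor $L$-function. By a theorem of Chen and Ichino \cite{CI}, $\omega_\pi L(1,\pi,\mathrm{Ad})$ then depends only on $q$, on $\pi_\infty$, and on whether $\pi$ is endoscopic.
\end{remark}

We write $L(s,\pi)$ for the finite part of the $L$-function of degree $2n$. For $\pi\in\mathcal F(q)$ we put
\[
\gamma_\infty(s)=\frac{L(\frac12+s,\pi_\infty)}{L(\frac12,\pi_\infty)},\qquad \Lambda(\tfrac12+s,\pi)=q^{s/2}\gamma_\infty(s)L(\tfrac12+s,\pi).
\]
We shall use three known facts. First, a generic cuspidal $\pi$ transfers to an isobaric sum of unitary cuspidal representations of symplectic type \cite{CKPSS,GRS}. Hence its completed $L$-function is entire, and $\Lambda(\frac12+s,\pi)=\pm\Lambda(\frac12-s,\pi)$. Second, its unramified Satake parameters satisfy $|\alpha_i|^{\pm1}\le p^\vartheta$ for some $\vartheta<\frac12$ depending only on $n$ \cite{LRS}. Third, $L(\frac12,\pi)\ge0$ \cite{LR}.

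Our object of study is the entire function of $s\in\C^{2m}$
\[
M(s,q)=\sum_{\pi\in\mathcal F(q)}\omega_\pi\prod_{i=1}^{2m}\Lambda(\tfrac12+s_i,\pi).
\]

\begin{lemma}\label{old}
Each oldform $\phi\in\mathcal B(q)$ has $\omega_\phi\ll q^{-n}$.
\end{lemma}

\begin{proof}
The group $K_0\cap K_1$ has index $\asymp q^{n(n+1)/2}$ in $K_0$ and $\asymp V_q$ in $K_1$. With our measure we therefore have $\|\phi_0\|^2\asymp q^n$.

There are $\asymp V_q$ Lagrangians in $\F_q^{2n}$. Of these, $O(q^{j(n-j)+j(j-1)/2})$ meet a given one in codimension $j$. The corresponding elements of $K^+$ lie in $K_0q^{1_S}K_0$ with $S=\{1,\dots,j\}$. On this double coset the spherical function is $O(q^{-jn+j^2/2+j\vartheta})$, by Macdonald's formula. So the terms with $j\ge1$ in $\|\mathrm{Tr}_\eta\phi_0\|^2$ are smaller than the diagonal by a factor $O(q^{\vartheta-1/2})$. Hence $\|\mathrm{Tr}_\eta\phi_0\|^2\asymp V_qq^n$. Since $\rho(\mathrm{Tr}_\eta\phi_0)=V_q\,\rho(\phi_0)$, the lemma follows.
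\end{proof}

\subsection{The Kuznetsov formula}
We integrate the kernel \eqref{kernel} over $U\times U$, as in \cite{Com21,Com24}.

\begin{lemma}\label{kuznetsov}
Let $\lambda=(\lambda_p)$ be a family of dominant weights, almost all zero. Let $\alpha_p(\phi)$ denote the Satake parameters of $\phi$. For large $q$,
\[
\sum_{\phi\in\mathcal B(q)}\omega_\phi\prod_p\spc_{\lambda_p}(\alpha_p(\phi))=\delta_{\lambda=0}+O_\lambda(q^{-1}).
\]
\end{lemma}

\begin{proof}
Put $f=f_\infty\otimes1_{K(q)}$ and $t=(p^{\lambda_p})_p$. Choose $h\in H(\R)$ with $W_\infty(h)\ne0$. By \eqref{kernel} and the Casselman--Shalika formula, the sum in the lemma multiplied by $V_q|W_\infty(h)|^2\delta_H^{1/2}(t)$ equals
\[
\iint_{(U(\Q)\back U(\A))^2}\sum_{\gamma\in H(\Q)}f(h^{-1}u_1^{-1}\gamma u_2th)\overline{\psi(u_1)}\psi(u_2)\,du_1du_2 .
\]
We may take the finite parts of $u_1,u_2$ in $U(\hat\Z)$ and their infinite parts in a compact set.

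There is an integer $d$, depending only on $\lambda$, such that every contributing $\gamma$ has entries in $(dq)^{-1}\Z$ and the $f$-coordinates of each $\gamma e_i$ lie in $qd^{-1}\Z$. If $\gamma X_n\ne X_n$, one of these coordinates is non-zero, so $\|\gamma\|\gg q$. By \eqref{decay}, such $\gamma$ contribute $O(q^{C-A_0})$ in total.

The stabiliser of $X_n$ is a union of double cosets $U\gamma U$ with $\gamma\in wT_H(\Q)$, where $w$ is a permutation of $\{1,\dots,n\}$. Such a coset contributes only if $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $U\cap\gamma^{-1}U\gamma$. Then every simple root which $w$ keeps positive must remain simple. Applied to the short simple root this gives $w(n)=n$. The next simple root gives $w(n-1)=n-1$, and so on. Thus $w=1$, and $\gamma=1$ because $H$ is adjoint. By \eqref{Winf}, the identity contributes $\delta_{\lambda=0}V_q|W_\infty(h)|^2$.
\end{proof}

For $s\in\C^{2m}$ define
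\begin{equation}\label{Zdef}
\mathcal Z(s)=\prod_{i=1}^{2m}\gamma_\infty(s_i)\cdot\frac{\prod_{i<j}\zeta(1+s_i+s_j)}{\zeta(m+s_1+\dots+s_{2m})}.
\end{equation}

\begin{corollary}\label{diagonal}
If $\re s_i>1$ for all $i$, then $q^{-(s_1+\dots+s_{2m})/2}M(s,q)\to\mathcal Z(s)$ as $q\to\infty$.
\end{corollary}

\begin{proof}
The Euler products converge uniformly in $\pi$. By Lemmas~\ref{old} and~\ref{kuznetsov}, we may therefore replace each Euler factor by its average over the compact group $\mathrm{USp}_{2n}$. With $t_i=p^{-1/2-s_i}$, that average is the Hilbert series of the symplectic invariants of $2n+2$ vectors in $\C^{2n}$. These invariants are generated by the pairings, and the only relation is the Pfaffian \cite[Ch.~VI]{Wey}. The average is thus $(1-t_1\cdots t_{2m})\prod_{i<j}(1-t_it_j)^{-1}$.
\end{proof}

\section{Eisenstein series and the spectral side}

\subsection{Definition of the period}\label{period}
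Let $s'\in\C^m$ and let $v$ be a smooth function on $(K_\infty\cap B(\R))\back K_\infty$. We extend $v$ to a section of the principal series $I_{s'}$ by
\[
v_{s'}(utk)=\prod_i|t_i|^{s'_i+m-i}\,v(k),
\]
and we let $E(g,v,s')$ be the meromorphic continuation of $\sum_{\gamma\in B(\Z)\back\Gamma}v_{s'}(\gamma g)$. By \cite{Lap}, for $s'$ in a given bounded set there are $r$ and $C$ such that
\begin{equation}\label{Ebound}
E(g,v,s')\ll\|v\|_{C^r}\|g\|^C,
\end{equation}
locally uniformly away from a divisor. Derivatives in $g$ can be moved onto $v$, so they satisfy a bound with the same exponent $C$.

We write $s=(s',s'')\in\C^m\times\C^m$ and work in the polydisc
\[
\mathcal D=\{s:|s_i|<4\text{ for all }i\}.
\]
The symbol $\mathcal S$ denotes a proper analytic subset of $\mathcal D$, independent of $q$, which we enlarge finitely many times. Unless stated otherwise, estimates are locally uniform on $\mathcal D\smallsetminus\mathcal S$. We put $|\re s|=\sum_i|\re s_i|$.

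We shall choose two infinitely differentiable vectors $v',v''$ below. Put
\[
v^\circ=\int_{H(\R)}f_\infty(h)I_{s'}(h)v'\,dh .
\]
The $C^r$ norm of $I_{s'}(h)v'$ grows polynomially in $\|h\|$. So by \eqref{decay}, $v^\circ$ is smooth in the sense of Remark~\ref{convention}, and it is holomorphic in $s'$. By \eqref{projection}, the function $h\mapsto E(\tilde d_Nh,v^\circ,s')$ is a cusp form on $\Gamma_N\back H(\R)$ for every $N$. Hence the period
\begin{equation}\label{Pdef}
\mathcal P(s,q)=\int_{\Gamma_q\back H(\R)}E(\tilde d_qh,v^\circ,s')E(\tilde d_qh,v'',s'')\,dh
\end{equation}
converges, and
\begin{equation}\label{Pspec}
\mathcal P(s,q)=\sum_{\phi\in\mathcal B(q)}\int\overline{\phi(h)}E(\tilde d_qh,v',s')\,dh\int\phi(h)E(\tilde d_qh,v'',s'')\,dh .
\end{equation}

\subsection{The Rankin--Selberg integral}

\begin{lemma}\label{RS}
There is a meromorphic function $Z(v,s')$, independent of $q$, such that the newform $\phi$ of any $\pi\in\mathcal F(q)$ satisfies
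\[
\int_{\Gamma_q\back H(\R)}\phi(h)E(\tilde d_qh,v,s')\,dh=\frac{q^{nm/4}}{V_q}\,\rho(\phi)\,Z(v,s')\prod_{i=1}^mq^{s'_i/2}L(\tfrac12+s'_i,\pi).
\]
For an oldform of sign $\eta$ the same holds with the extra factor $\prod_i(1+\eta q^{-s'_i})$. For a non-generic form the integral vanishes. The vector $v$ can be chosen so that $Z(v,\cdot)$ is not identically zero.
\end{lemma}

\begin{proof}
We recall the unfolding from \cite{GPSR,Sou}. Adelically, the Eisenstein series is spherical at all finite places, and it is evaluated at $d_qhd_q^{-1}\tilde d_q$ with $h\in H(\A)$. Let $P=P_{X_m}$. Intersection with $x_1^\perp$ identifies $P\back G$ with the variety of maximal isotropic subspaces of $x_1^\perp$, on which $H$ acts transitively. The group $P\cap H$ maps onto the mirabolic subgroup of $\GL(X_m)$, with a unipotent kernel $U_0\subset U$.

Take $s'$ in the cone of convergence, with $\re\sum s_i'$ large compared with the differences of the $s_i'$. We unfold the sum over $P(\Q)\back G(\Q)$ and integrate over $U_0(\Q)\back U_0(\A)$. The constant term of $\phi$ along $U_0$ is a cuspidal function on the mirabolic subgroup, so it has the usual Whittaker expansion. Unfolding that expansion gives
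\[
\int_{U(\A)\back H(\A)}W_\phi(h)\,\mathcal W(d_qhd_q^{-1}\tilde d_q)\,dh .
\]
Here $W_\phi$ is the Whittaker function of $\phi$, and $\mathcal W$ is the Jacquet integral of the section along $\GL(X_m)$ for the character $\overline\psi$. This integral vanishes if $W_\phi=0$, and otherwise it is an Euler product.

Let $S_\mu$ be the Schur polynomial in $m$ variables, with $S_\mu=0$ unless $\mu$ is non-increasing. At a prime $p$ we have
\[
\mathcal W_p(p^\mu)=\prod_{i<j}(1-p^{-1-s'_i+s'_j})\cdot\delta_G^{1/2}(p^\mu)S_\mu(p^{-s'}).
\]
We omit the first product for the moment and put $t_i=p^{-1/2-s'_i}$. For $p\ne q$ the local integral is
\begin{equation}\label{littlewood}
\sum_{\lambda\in\Z^n}\spc_\lambda(\alpha)S_{(\lambda,0)}(t)=\frac{\prod_{i<j\le m}(1-t_it_j)}{\prod_{i\le m}\prod_{j\le n}(1-t_i\alpha_j)(1-t_i\alpha_j^{-1})}.
\end{equation}
This is Littlewood's identity. It is valid with $n+1$ variables $t_i$ because universal symplectic characters of length $n+1$ specialise to zero on $\mathrm{Sp}_{2n}$ \cite{KT}.

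At $p=q$ we use \eqref{iwasawa}. Both double cosets attached to $\lambda$ have measure $V_q^{-1}\delta_H^{-1}(q^\lambda)$ in $U\back H$. The element $d_q\iota_nd_q^{-1}$ exchanges $e_n$ with $f_n$ and $f_m$ with $qe_m$. Hence
\[
d_q\,q^\lambda\iota_n^{\,l}\,d_q^{-1}\in q^{(\lambda,l)}G(\Z_q)\qquad(l=0,1).
\]
By \eqref{Weta}, the local integral is $V_q^{-1}$ times
\[
\sum_{l=0,1}\ \sum_{\lambda}\ \sum_Sz_\eta^{|S|+l}\spc_{\lambda-1_S}(\alpha)\,S_{(\lambda,l)}(t).
\]
By Pieri's rule this is \eqref{littlewood} multiplied by $\prod_{i\le m}(1+z_\eta t_i)$. For a newform, Lemma~\ref{local} shows that this last product converts the denominator of \eqref{littlewood} into the correct $L$-factor. For an oldform it is the extra factor in the statement.

At infinity the argument of $\mathcal W$ is $\tilde d_qh$. The element $\tilde d_q$ is central in $\GL(X_m)$, and it produces the factor $q^{nm/4+\sum s'_i/2}$. The formula therefore holds with
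\[
Z(v,s')=\prod_{i<j}\frac1{\zeta(1+s'_i-s'_j)\zeta(1+s'_i+s'_j)}\int_{U(\R)\back H(\R)}W_\infty(h)\mathcal W_\infty(h)\,dh .
\]
By Lemmas~\ref{old} and~\ref{kuznetsov}, some newform has $\rho(\phi)\ne0$. The formula for that form continues $Z$ meromorphically, and then the formula holds for all forms and all $s'$.

Suppose finally that the Archimedean integral vanishes for all $v$ and $s'$. Take $s'$ purely imaginary plus a large multiple of $(1,\dots,1)$, and localise $v$ on $P\back G=(P\cap H)\back H$. We find that every right translate of $W_\infty$, restricted to $\GL_n(\R)$ and twisted by a power of $|\det|$, is orthogonal to the Kirillov model of a unitary principal series of $\GL_m(\R)$. That model contains all smooth functions of compact support modulo the unipotent subgroup \cite[Prop.~5]{Jac}. So $W_\infty=0$, a contradiction.
\end{proof}

\subsection{The spectral side}

\begin{proposition}\label{spectral}
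We can choose $v',v''$ and a non-zero meromorphic function $\Xi$ on $\mathcal D$, all independent of $q$, such that
\[
q^{-n}\mathcal P(s,q)=\Xi(s)\Bigl(M(s,q)+O\bigl(q^{-n+|\re s|/2}\bigr)\Bigr).
\]
\end{proposition}

\begin{proof}
An element of $T_H(\Z)$ conjugates $\psi$ to $\overline\psi$. So the proof of Lemma~\ref{RS} applies to $\overline\phi$, with $\overline{\rho(\phi)}$ in place of $\rho(\phi)$ and with another fixed Archimedean Whittaker function. The $L$-function and the sign $\eta$ are unchanged. We insert both formulae in \eqref{Pspec}, choosing $v',v''$ so that neither function $Z$ vanishes identically. We have
\[
q^{nm/2}V_q^{-2}|\rho(\phi)|^2=q^n\omega_\phi .
\]
Let $\Xi$ be the product of the two functions $Z$ divided by $\prod_i\gamma_\infty(s_i)$. The newforms then give $q^n\,\Xi(s)M(s,q)$. The oldforms involve finitely many entire $L$-functions, and the factor $\prod_i(q^{s_i/2}+\eta q^{-s_i/2})\ll q^{|\re s|/2}$. Lemma~\ref{old} bounds their contribution.
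\end{proof}

\section{The geometric side}

\subsection{The product of the two Eisenstein series}
For a smooth vector $\xi$ in the completed tensor product of $I_{s'}$ and $I_{s''}$, define $\Psi(g,\xi)$ by linearity and continuity from
\[
\Psi(g,v_1\otimes v_2)=E(g,v_1,s')E(g,v_2,s'').
\]
Then $\Psi(gg',\xi)=\Psi(g,g'\xi)$. Let $\Psi_X$ be defined in the same way, with each Eisenstein series replaced by its constant term along $N_X$.

For $X\in\mathcal X$ of dimension $j$, let $\mathcal L_X$ be the set of linear forms $\ell(s)=\sum_{i\in S}\pm s_i$ in which $S$ contains exactly $j$ of the first $m$ indices and $j$ of the last $m$. If $X=X_m$ we require an even number of minus signs in each half. If $X=X_m'$ we require an odd number in each half. The sets $\mathcal L_X$ are disjoint, and we call their union $\mathcal L$.

The constant term of $E(\cdot,v,s')$ along $B$ has the Weyl conjugates of $s'$ as its exponents. We apply Lemma~\ref{controlled} to each Eisenstein series, viewed as a function with values in the dual of $C^r$. This shows that $\Psi$ is controlled with exponents
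\begin{equation}\label{exponents}
\varrho_X+\ell(s),\qquad\ell\in\mathcal L_X .
\end{equation}
We enlarge $\mathcal S$ so that, off $\mathcal S$, the numbers $\ell(s)$ are distinct and are not integers, and $\sum s_i'^2\ne\sum s_i''^2$.

\begin{lemma}\label{orthogonal}
The continuation of $Z_0(z,\xi)=\int_\Sie\beta(g)\Psi(g,\xi)\hgt(g)^{-z}dg$ vanishes at $z=0$.
\end{lemma}

\begin{proof}
Put $h_z(g)=\sum_{\gamma\in B(\Z)\back\Gamma}\beta(\gamma g)\hgt(\gamma g)^{-z}$, so that $Z_0(z,\xi)=\int_{\Gamma\back G(\R)}h_z\Psi(\cdot,\xi)$. On $\Sie$, the function $h_z\hgt^z$ is flat and entire in $z$. Let $Y$ lie in the Lie algebra of $G(\R)$. Since $h_0=1$, we have $Yh_z=z\,b_z\hgt^{-z}$, with $b_z$ flat and entire in $z$. Integrating by parts for $\re z$ large, we get
\[
Z_0(z,Y\xi)=-z\int_\Sie\beta\,b_z\,\Psi(\cdot,\xi)\hgt^{-z}.
\]
The integral on the right is regular at $z=0$, by Lemma~\ref{controlled} and \eqref{exponents}. Thus $Z_0(0,Y\xi)=0$.

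Now take dual bases $Y_a,Y^a$ for the Killing form. The difference of the Casimir operators of the two factors is
\[
\sum_a(Y_a\otimes1+1\otimes Y_a)(Y^a\otimes1-1\otimes Y^a).
\]
It acts by a non-zero scalar, since $\sum s_i'^2\ne\sum s_i''^2$. So every $\xi$ is a sum of vectors of the form $Y\xi_1$.
\end{proof}

\subsection{The theta lift}
Write $\mathbf n(x)=\left[\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right]$ and $\mathbf a(y)=\mathrm{diag}(y^{1/2},y^{-1/2})$. The group $\SL_2(\R)$ acts on Schwartz functions on $V(\R)$ by the Weil representation, with
\[
(\mathbf n(b)\mathbf a(y)\varphi)(x)=y^{m/2}e(bQ(x))\varphi(\sqrt y\,x).
\]
This action commutes with $G(\R)$. Since $V_\Z$ is even unimodular of signature $(m,m)$, summation over $V_\Z$ is invariant under $\SL_2(\Z)$.

For $x$ near $x_1$ choose $g_x\in G(\R)$, depending smoothly on $x$, such that $x=\sqrt{Q(x)}\,g_xx_1$. Let $\chi_1\ge0$ be a smooth function supported near $x_1$, whose integral over the quadric $\{Q=1\}\cong H(\R)\back G(\R)$ is $1$. We define the vector-valued Schwartz function
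\[
\Phi(x)=\chi_1(x)\,g_x(v^\circ\otimes v''),
\]
and we put
\[
F(\sigma,g)=\sum_{x\in V_\Z}\Psi\bigl(g,(\sigma\Phi)(g^{-1}x)\bigr),\qquad\Theta(\sigma)=\int_{\Gamma\back G(\R)}F(\sigma,g)\,dg .
\]
The function $F$ is left invariant under $\SL_2(\Z)\times\Gamma$.

\begin{proposition}\label{modular}
The function $F(\sigma,g)$ and its derivatives in $\sigma$ are rapidly decreasing in $g\in\Sie$. The function $\Theta$ is smooth and of uniform moderate growth on $\SL_2(\Z)\back\SL_2(\R)$. For every odd prime $q$,
\begin{equation}\label{coefficient}
\mathcal P(s,q)=q^{m/2}\int_0^1\Theta\bigl(\mathbf n(x)\mathbf a(1/q)\bigr)e(-qx)\,dx .
\end{equation}
\end{proposition}

\begin{proof}
For $X\in\mathcal X\cup\{X_{m-1}\}$ put
\[
F_X(\sigma,g)=\sum_{x\in(V_\Z\cap X^\perp)/(V_\Z\cap X)}\int_{X(\R)}\Psi_X\bigl(g,(\sigma\Phi)(g^{-1}(x+x'))\bigr)\,dx' .
\]

\emph{Approximation by $F_X$.} Let $g=uak\in\Sie$, with $u$ bounded and $ae_i=t_ie_i$. Put $t_i^*=t_i$ for $i<m$, $t_m^*=\max(t_m,t_m^{-1})$ and $t^*_{m+1}=1$. The ratios $R_j=t^*_j/t^*_{j+1}$ are $\gg1$, and their product is $\hgt(g)$. Given $j$, let $X=X_j$, except that we take $X=X_m'$ if $j=m$ and $t_m<1$. We claim that
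\begin{equation}\label{approx}
F(\sigma,g)-F_X(\sigma,g)\ll\|\sigma\|^{O_A(1)}\hgt(g)^CR_j^{-A}.
\end{equation}
Indeed, every root in $N_X$ is $\gg R_j$ at $a$, so $\Psi$ may be replaced by $\Psi_X$ \cite[I.2.10--12]{MW}. A lattice vector outside $X^\perp$ has $\|g^{-1}x\|\gg R_j$, so these vectors may be discarded. Finally, $g^{-1}(V_\Z\cap X)$ has a basis of vectors of length $O(R_j^{-1})$. By Poisson summation, the sum over each coset of $V_\Z\cap X$ may be replaced by an integral. In each step the error is bounded using a Schwartz seminorm of $\sigma\Phi$, and these seminorms grow polynomially in $\|\sigma\|$.

\emph{Vanishing of $F_X$.} Suppose first that $\sigma$ is upper triangular. Then $\sigma\Phi$ has compact support in $\{Q>0\}$. So $F(\sigma,g)$ has $O(\hgt(g)^C)$ non-zero terms, and they come from finitely many $\Gamma$-orbits of multiples of the vectors $x_N$. By the definition of $\Phi$, each term is a bounded multiple of
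\[
E(\tilde d_Nh,v^\circ,s')E(\tilde d_Nh,v'',s''),
\]
where $h\in H(\R)$ and $\Gamma\tilde d_Nh$ is at bounded distance from $\Gamma g$. The first factor is a cusp form in $h$. The minimum of $\|\gamma h\|$ over $\gamma\in\Gamma_N$ is $\gg\hgt(g)$. Hence $F(\sigma,\cdot)$ is rapidly decreasing. By invariance, this remains true on the $\SL_2(\Z)$-translates of the upper triangular subgroup, which form a dense subset of $\SL_2(\R)$.

Fix $\sigma$ in this dense subset and fix $g=uak$. The function $\tau\mapsto F_X(\sigma,ua_X(\tau)ak)$ is a finite linear combination of powers $\tau^\lambda$, with $|\re\lambda|$ bounded in terms of $n$. By \eqref{approx} and the decay of $F$, it is $O(\tau^{C-A})$ as $\tau\to\infty$. For $A$ large it must therefore vanish. By continuity, $F_X(\sigma,g)=0$ for all $\sigma$ and $g$.

\emph{Conclusion.} Some $R_j$ is at least $\hgt(g)^{1/m}$. So \eqref{approx} shows that $F$ is rapidly decreasing in $g$, and that $\Theta$ has moderate growth. A right derivative in $\sigma$ only changes $\Phi$, and the corresponding derivative of $F_X$ is still zero. Hence the derivatives satisfy the same bounds, with the same power of $\|\sigma\|$.

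The right-hand side of \eqref{coefficient} equals
\[
\int_{\Gamma\back G(\R)}\sum_{Q(x)=q}\Psi\bigl(g,\Phi(g^{-1}x/\sqrt q)\bigr)\,dg,
\]
which converges absolutely by the argument above. The vectors of norm $q$ form the single orbit $\Gamma x_q$. We unfold and write $g=\tilde d_qhg_y^{-1}$, with $h\in\Gamma_q\back H(\R)$ and $Q(y)=1$. The integrand becomes $\chi_1(y)\Psi(\tilde d_qh,v^\circ\otimes v'')$, and we obtain \eqref{Pdef}.
\end{proof}

\subsection{The contribution of the isotropic vectors}
For $\ell\in\mathcal L$ put $\nu_\ell=(m+\ell(s))/2$.

\begin{proposition}\label{cusp}
There are smooth functions $b_\ell$ on $\SO_2(\R)$, holomorphic in $s\in\mathcal D\smallsetminus\mathcal S$, such that
\[
\Theta(\mathbf n(x)\mathbf a(y)k)-\sum_{\ell\in\mathcal L}b_\ell(k)y^{\nu_\ell}
\]
is bounded for $y\ge\frac12$, together with its right derivatives of order at most $3$.
\end{proposition}

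\begin{proof}
Since $\Theta$ has uniform moderate growth, it suffices to consider its constant term. This is $y^{m/2}J(\sqrt y)$, where $\varphi=k\Phi$ and
\[
J(Y)=\int_{\Gamma\back G(\R)}\sum_{\substack{x\in V_\Z\\Q(x)=0}}\Psi\bigl(g,\varphi(Yg^{-1}x)\bigr)\,dg .
\]
Let $J(Y,z)$ be the integral of the same integrand over $\Sie$ against $\beta\hgt^{-z}$. By Proposition~\ref{modular} it is holomorphic in $\re z>-1$, and $J(Y,0)=J(Y)$.

For $\re w=A$ large, put
\[
\varphi_w(x)=\int_0^\infty\varphi(\tau x)\tau^w\frac{d\tau}\tau,\qquad\mathcal I_w(g)=\sum_{\substack{0\ne x\in V_\Z\\Q(x)=0}}\varphi_w(g^{-1}x).
\]
The function $\varphi_w$ is homogeneous of degree $-w$. The series $\mathcal I_w$ converges and has uniform moderate growth, with bounds that decrease rapidly in $\operatorname{Im}w$.

Let $X\in\mathcal X$ have dimension $j$. The constant term of $\mathcal I_w$ along $N_X$ is a sum of integrals over $N_X(\R)$-orbits. They are of three kinds.
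\begin{itemize}
\item If $x\in X$, the orbit is a point, and $a_X(\tau)$ acts by $\tau^w$.
\item If $x\in X^\perp\smallsetminus X$, the orbit is $x+X(\R)$, and $a_X(\tau)$ acts by $\tau^j$.
\item If $x\notin X^\perp$, the orbit is the set of isotropic vectors in $x+X^\perp(\R)$. It is parametrised by $2m-2j$ coordinates in $X^\perp/X$ and $j-1$ coordinates in $X$. The map $\tau^{-1}a_X(\tau)^{-1}$ preserves it and scales these coordinates by $\tau^{-1}$ and $\tau^{-2}$ respectively. So $a_X(\tau)$ acts by $\tau^{2n-w}$.
\end{itemize}
By Lemma~\ref{controlled} and \eqref{exponents}, the integral
\[
Z_1(w,z)=\int_\Sie\beta(g)\,\Psi\bigl(g,\mathcal I_w(g)\bigr)\hgt(g)^{-z}dg
\]
is a finite sum of quotients. Their numerators are holomorphic in $\re z>-1$ and rapidly decreasing in $\operatorname{Im}w$. Each denominator has at most one factor for each $X$, and that factor is one of
\begin{equation}\label{denominators}
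z-\ell(s)-w,\qquad z-\ell(s)-j,\qquad z-\ell(s)-2n+w\qquad(\ell\in\mathcal L_X).
\end{equation}

Let $\mathsf p(t)=\prod_{\ell\in\mathcal L}(t-\ell(s))$. For $\re z$ large, Mellin inversion gives
\[
\mathsf p(Y\partial_Y+z)J(Y,z)=\mathsf p(z)Z_0(z,\varphi(0))+\frac1{2\pi i}\int_{\re w=A}\mathsf p(z-w)Z_1(w,z)Y^{-w}\,dw .
\]
The polynomial $\mathsf p(z-w)$ cancels all factors of the first kind in \eqref{denominators}. Those of the second kind do not depend on $w$, and they are non-zero at $z=0$. Those of the third kind have real part at least $1$, since $A$ is large. We may therefore continue the identity to $z=0$. By Lemma~\ref{orthogonal} we obtain
\[
\mathsf p(Y\partial_Y)J(Y)\ll Y^{-A}.
\]
The same bound holds after applying $Y\partial_Y$ or differentiating in $k$.

The roots of $\mathsf p$ are simple and have real part greater than $-A$. Variation of constants now gives
\[
J(Y)=\sum_\ell b_\ell(k)Y^{\ell(s)}+O(Y^{-A})\qquad(Y\gg1),
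\]
and this expansion may be differentiated. With $\mathsf p_\ell(t)=\mathsf p(t)/(t-\ell(s))$, we have
\[
\mathsf p_\ell(\ell(s))\,b_\ell(k)=\lim_{Y\to\infty}Y^{-\ell(s)}\,\mathsf p_\ell(Y\partial_Y)J(Y).
\]
The limit is locally uniform in $s$, so $b_\ell$ is holomorphic in $s$.
\end{proof}

\subsection{The Fourier coefficients}

\begin{proposition}\label{geometric}
There are functions $C_\ell$, independent of $q$ and holomorphic on the connected sets $\{s\in\mathcal D\smallsetminus\mathcal S:\re\ell(s)>-n\}$, such that
\[
q^{-n}\mathcal P(s,q)=\sum_{\substack{\ell\in\mathcal L\\\re\ell(s)\ge-n+\frac1{10}}}C_\ell(s)\,q^{\ell(s)/2}+O(q^{-n/2+\theta}).
\]
\end{proposition}

\begin{proof}
Let $\chi$ be smooth, with $\chi(y)=0$ for $y\le1$ and $\chi(y)=1$ for $y\ge2$. Let $\Theta_\ell$ be the incomplete Eisenstein series for $\SL_2(\Z)$ formed from $\chi(y)y^{\nu_\ell}b_\ell(k)$. By Proposition~\ref{cusp}, the difference $\mathcal R=\Theta-\sum_\ell\Theta_\ell$ is bounded, together with its derivatives of order at most $3$. We write $a_q(\cdot)$ for the integral in \eqref{coefficient}, applied to any of these functions.

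We may subtract a constant from $\mathcal R$ without changing $a_q(\mathcal R)$. On the orthogonal complement of the constants in $L^2(\SL_2(\Z)\back\SL_2(\R))$, the unitarily normalised Hecke operator $T_q$ has norm at most $2q^\theta$, by the bound of Kim and Sarnak \cite[Appendix~2]{Kim}. It commutes with right derivatives. So Sobolev's inequality gives $T_q\mathcal R(\mathbf n(x))\ll q^\theta$. On the other hand, the definition of $T_q$ gives
\[
\int_0^1T_q\mathcal R(\mathbf n(x))e(-x)\,dx=q^{1/2}a_q(\mathcal R).
\]
Hence $a_q(\mathcal R)\ll q^{-1/2+\theta}$.

We compute $a_q(\Theta_\ell)$ by the Bruhat decomposition. Only moduli $c\le\sqrt q$ occur, and for them the Ramanujan sum at the prime $q$ equals $\mu(c)$. Thus
\[
a_q(\Theta_\ell)=\frac1q\sum_{c\ge1}\mu(c)\int_\R\chi\Bigl(\frac q{c^2(1+u^2)}\Bigr)\Bigl(\frac q{c^2(1+u^2)}\Bigr)^{\nu_\ell}b_\ell(k_u)e(-u)\,du,
\]
where $k_u$ is the compact component of $\left[\begin{smallmatrix}0&-1\\1&u\end{smallmatrix}\right]$.

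If $\re\nu_\ell<\frac{11}{20}$, we may bound the power by the one with exponent $\frac{11}{20}$, because its base is at least $1$ on the support of $\chi$. This gives $a_q(\Theta_\ell)\ll q^{-9/20}$. If $\re\nu_\ell\ge\frac{11}{20}$, we remove $\chi$ at the cost of an error
\[
\ll\frac1q\sum_{c\ge1}\int_{c^2(1+u^2)\ge q/2}\Bigl(\frac q{c^2(1+u^2)}\Bigr)^{\re\nu_\ell}du\ll\frac{\log q}{\sqrt q}.
\]
What remains is $C_\ell(s)q^{\nu_\ell-1}$, where
\[
C_\ell(s)=\frac1{\zeta(2\nu_\ell)}\int_\R(1+u^2)^{-\nu_\ell}b_\ell(k_u)e(-u)\,du .
\]
This function is holomorphic for $\re\nu_\ell>\frac12$, that is, for $\re\ell(s)>-n$. All the errors are $O(q^{-1/2+\theta})$. Multiplying by $q^{m/2-n}$ completes the proof.
\end{proof}

\section{The final formula}

It remains to compare the two sides. Let $\mathcal E$ be the set of $\epsilon\in\{\pm1\}^{2m}$ with $\prod_i\epsilon_i=1$. For $\epsilon\in\mathcal E$ write $\epsilon s=(\epsilon_is_i)_i$ and $\ell_\epsilon(s)=\sum_i\epsilon_is_i$. The forms $\ell_\epsilon$ are exactly the elements of $\mathcal L_{X_m}\cup\mathcal L_{X_m'}$.

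Let $\mathfrak W$ be the group generated by $\mathcal E$ and by the permutations of the $2m$ coordinates. By the functional equation, $M(s,q)$ is invariant under $\mathfrak W$. We enlarge $\mathcal S$ so that it contains the zeros and poles of $\Xi$ and is stable under $\mathfrak W$.

\begin{proposition}\label{comparison}
Locally uniformly on $\mathcal D\smallsetminus\mathcal S$,
\[
M(s,q)=\sum_{\substack{\epsilon\in\mathcal E\\\re\ell_\epsilon(s)\ge-n+\frac1{10}}}q^{\ell_\epsilon(s)/2}\mathcal Z(\epsilon s)+O\bigl(q^{-n/2+\theta}+q^{-n+|\re s|/2}\bigr).
\]
\end{proposition}

\begin{proof}
By Propositions~\ref{spectral} and~\ref{geometric}, the formula holds with the main term replaced by $\sum_\ell B_\ell(s)q^{\ell(s)/2}$. Here $B_\ell=C_\ell/\Xi$, and the sum is over those $\ell\in\mathcal L$ with $\re\ell(s)\ge-n+\frac1{10}$. We put $B_\ell=0$ for linear forms outside $\mathcal L$, and we determine the $B_\ell$.

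Let $s$ be purely imaginary and in general position, and let $w\in\mathfrak W$. Since $M(ws,q)=M(s,q)$, the trigonometric polynomial
\[
\sum_\ell B_\ell(s)e^{t\ell(s)}-\sum_\ell B_\ell(ws)e^{t\ell(ws)}
\]
tends to zero along $t=\frac12\log q$. The gaps in this sequence tend to zero, so the polynomial tends to zero as $t\to\infty$. It therefore vanishes identically. We conclude that
\begin{equation}\label{symmetry}
B_{\ell\circ w}(s)=B_\ell(ws),
\end{equation}
first for these $s$, and then everywhere by analytic continuation.

Suppose that $\ell\in\mathcal L_X$ with $j=\dim X<m$. Exchange a variable of the first half which occurs in $\ell$ with a variable of the second half which does not. The resulting form involves $j-1$ variables of the first half and $j+1$ of the second, so it is not in $\mathcal L$. By \eqref{symmetry}, $B_\ell=0$.

For the remaining forms, \eqref{symmetry} gives $B_{\ell_\epsilon}(s)=B_{\ell_1}(\epsilon s)$, where $\ell_1(s)=\sum_is_i$. If $\re s_i>1$ for all $i$, the term $\ell_1$ dominates the other terms and the error. So Corollary~\ref{diagonal} shows that $B_{\ell_1}=\mathcal Z$ there. This identity extends to the connected domain of $B_{\ell_1}$.
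\end{proof}

\begin{theorem}\label{main}
Let $n\ge2$, and let $\pi_\infty$ be a generic discrete series of the split group $\SO_{2n+1}(\R)$ whose infinitesimal character is sufficiently far from the walls, in terms of $n$ alone. Let $q$ be an odd prime. Then, uniformly for $|s_i|\le1$ and $\sum_i|\re s_i|\le\frac12$,
\begin{multline*}
\sum_{\pi\in\mathcal F(q)}\omega_\pi\prod_{i=1}^{2n+2}\Lambda(\tfrac12+s_i,\pi)\\
=\sum_{\substack{\epsilon\in\{\pm1\}^{2n+2}\\\epsilon_1\cdots\epsilon_{2n+2}=1}}\ \prod_iq^{\epsilon_is_i/2}\gamma_\infty(\epsilon_is_i)\cdot\frac{\prod_{i<j}\zeta(1+\epsilon_is_i+\epsilon_js_j)}{\zeta(n+1+\sum_i\epsilon_is_i)}+O\bigl(q^{-\frac n2+\frac7{64}}\bigr).
\end{multline*}
The singularities of the main term are removable. The implied constant depends only on $n$ and $\pi_\infty$.
\end{theorem}

\begin{proof}
Consider the open set $\{s\in\mathcal D:|\re s|<1\}$. On it the main term has at most simple poles, along the hyperplanes $s_i=\pm s_j$. It is invariant under the reflections in these hyperplanes, so it is holomorphic.

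The difference of the two sides is thus holomorphic. By Proposition~\ref{comparison} it is $O(q^{-n/2+\theta})$, locally uniformly off $\mathcal S$. Given a point of $\mathcal S$, choose a complex line through it which is not contained in $\mathcal S$. In that line, choose a small circle about the point which avoids $\mathcal S$. The small translates of this circle also avoid $\mathcal S$. Cauchy's formula on these circles extends the bound to a neighbourhood of the point.
\end{proof}

At $s=0$ the main term is a polynomial in $\log q$ of degree $(n+1)(2n+1)$. For $n=2$ this gives \eqref{sixth}. Replacing $s_1$ by $-s_1$ inserts the root number of $\pi$ in the sum, so the theorem also evaluates the moments over the even and the odd forms separately.

\begin{corollary}\label{lower}
Under the same hypotheses, for every integer $1\le k\le2n+2$ we have
\[
\sum_{\pi\in\mathcal F(q)}\omega_\pi L(\tfrac12,\pi)^k\sim a_kg_k(\log q)^{k(k-1)/2},\qquad g_k=2^{k-1}\prod_{j=1}^{k-1}\frac{j!}{(2j)!},
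\]
where $a_k=1$ for $k\le2n+1$ and $a_{2n+2}=1/\zeta(n+1)$.
\end{corollary}

\begin{proof}
Write $s=(t,u)$, with $t\in\C^k$ near $0$ and $u\in\C^{2m-k}$ near $(2,\dots,2)$. Divide the formula of Proposition~\ref{comparison} by $\prod_jq^{u_j/2}\gamma_\infty(u_j)$. The error, and the terms in which some $u_j$ has a minus sign, become $O(q^{-1/2})$. The sum of the other terms is holomorphic, by symmetry in $t$. As in the previous proof, the estimate extends across $\mathcal S$.

Now let $t\to0$. The sum over signs becomes a polynomial in $\log q$, with coefficients holomorphic in $u$. Its leading term is obtained by replacing $\zeta(1+\epsilon_it_i+\epsilon_jt_j)$ by $(\epsilon_it_i+\epsilon_jt_j)^{-1}$. This is the usual sum for the orthogonal group, and its value at $t=0$ is $g_k(\log q)^{k(k-1)/2}$ \cite{KS,CFKRS}. Hence, uniformly in $u$,
\begin{equation}\label{mixed}
\sum_\pi\omega_\pi L(\tfrac12,\pi)^k\prod_jL(\tfrac12+u_j,\pi)=\bigl(g_k\,\mathcal G(u)+o(1)\bigr)(\log q)^{k(k-1)/2},
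\end{equation}
where
\[
\mathcal G(u)=\frac{\prod_j\zeta(1+u_j)^k\prod_{j<j'}\zeta(1+u_j+u_{j'})}{\zeta(m+\sum_ju_j)}.
\]
If $k=2m$ we are done. Otherwise $\mathcal G$ is a Dirichlet series in $u$ with constant term $1$, and so is $\prod_jL(\frac12+u_j,\pi)$. In both, the coefficient of $\prod_ja_j^{-u_j}$ is $O(\prod_ja_j^{1/2})$, uniformly in $\pi$.

The measure $\sum_{a\ge1}a^{-3/2}\delta_{\log a}$ has an exponential moment, so polynomials are dense in its $L^1$ space. Given $\varepsilon>0$, there is therefore a polynomial $R$ with
\[
R(0)=1,\qquad\sum_{a\ge2}a^{-3/2}|R(\log a)|<\varepsilon .
\]
Apply $\prod_jR(-\partial_{u_j})$ to \eqref{mixed} at $u=(2,\dots,2)$. Each of the two Dirichlet series becomes $1+O(\varepsilon)$. Since $L(\frac12,\pi)\ge0$, we obtain
\[
(1+O(\varepsilon))\sum_\pi\omega_\pi L(\tfrac12,\pi)^k=\bigl(g_k+O(\varepsilon)+o(1)\bigr)(\log q)^{k(k-1)/2}.
\]
Letting $q\to\infty$ and then $\varepsilon\to0$ gives the result.
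\end{proof}

\begin{thebibliography}{CFKRS05}

\bibitem[Blo19]{Blo} V. Blomer, \emph{Spectral summation formula for $\GSp(4)$ and moments of spinor $L$-functions}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[BD26]{BD} V. Blomer and S. Das, \emph{Moments and joint nonvanishing of symplectic $L$-functions}, arXiv:2604.21195.

\bibitem[BK19]{BK} V. Blomer and R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. \textbf{168} (2019).

\bibitem[Bor69]{Bor} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[CS80]{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. \textbf{41} (1980).

\bibitem[CI19]{CI} S.-Y. Chen and A. Ichino, \emph{On Petersson norms of generic cusp forms and special values of adjoint $L$-functions for $\GSp_4$}, arXiv:1902.06429.

\bibitem[Che21]{Che} Y. Cheng, \emph{Rankin--Selberg integrals for $\SO_{2n+1}\times\GL_r$ attached to newforms and oldforms}, arXiv:2106.12267.

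\bibitem[CKPSS04]{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES \textbf{99} (2004).

\bibitem[Com21]{Com21} F. Comtat, \emph{A relative trace formula approach to the Kuznetsov formula on $\GSp_4$}, arXiv:2107.08755.

\bibitem[Com24]{Com24} F. Comtat, \emph{A weighted vertical Sato--Tate law for Maa{\ss} forms on $\GSp_4$}, arXiv:2409.06027.

\bibitem[CLM25]{CLM} F. Comtat, D. Lesesvre and S. H. Man, \emph{An effective version of the Kuznetsov trace formula for $\GSp(4)$}, arXiv:2502.17234.

\bibitem[CFKRS05]{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein and N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005).

\bibitem[DJN26]{DJN} J. Dobrowolski, S. Jana and R. Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.

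\bibitem[Duk95]{Duke} W. Duke, \emph{The critical order of vanishing of automorphic $L$-functions with large level}, Invent. Math. \textbf{119} (1995).

\bibitem[GPSR87]{GPSR} S. Gelbart, I. Piatetski-Shapiro and S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. 1254, Springer, 1987.

\bibitem[GRS01]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{Generic automorphic forms on $\SO(2n+1)$: functorial lift to $\GL(2n)$, endoscopy, and base change}, Int. Math. Res. Not. (2001).

\bibitem[Jac10]{Jac} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. \textbf{178} (2010).

\bibitem[JLR99]{JLR} H. Jacquet, E. Lapid and J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[JN21]{JN} S. Jana and R. Nunes, \emph{Spectral reciprocity for $\GL(n)$ and simultaneous non-vanishing of central $L$-values}, arXiv:2111.02297.

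\bibitem[KS00]{KS} J. Keating and N. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. \textbf{214} (2000).

\bibitem[Kim03]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[KT87]{KT} K. Koike and I. Terada, \emph{Young-diagrammatic methods for the representation theory of the classical groups of type $B_n$, $C_n$, $D_n$}, J. Algebra \textbf{107} (1987).

\bibitem[KMV00]{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Mollification of the fourth moment of automorphic $L$-functions and arithmetic applications}, Invent. Math. \textbf{142} (2000).

\bibitem[KM90]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990).

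\bibitem[Lap08]{Lap} E. Lapid, \emph{A remark on Eisenstein series}, in Eisenstein series and applications, Progr. Math. 258, Birkh\"auser, 2008.

\bibitem[LR03]{LR} E. Lapid and S. Rallis, \emph{On the nonnegativity of $L(\frac12,\pi)$ for $\SO_{2n+1}$}, Ann. of Math. \textbf{157} (2003).

\bibitem[LRS99]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. \textbf{66}, Part 2 (1999).

\bibitem[Man21]{Man} S. H. Man, \emph{A density theorem for $\mathrm{Sp}(4)$}, arXiv:2101.09602.

\bibitem[MV10]{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem[MW95]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem[NV21]{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

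\bibitem[Shi75]{Shi} T. Shintani, \emph{On construction of holomorphic cusp forms of half integral weight}, Nagoya Math. J. \textbf{58} (1975).

\bibitem[Sou93]{Sou} D. Soudry, \emph{Rankin--Selberg convolutions for $\SO_{2l+1}\times\GL_n$: local theory}, Mem. Amer. Math. Soc. \textbf{105} (1993), no. 500.

\bibitem[TV72]{TV} P. Trombi and V. S. Varadarajan, \emph{Asymptotic behaviour of eigenfunctions on a semisimple Lie group: the discrete spectrum}, Acta Math. \textbf{129} (1972).

\bibitem[Wal84]{Wal84} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.

\bibitem[Wal92]{Wal92} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[Wey39]{Wey} H. Weyl, \emph{The classical groups}, Princeton University Press, 1939.

\bibitem[Zag81]{Zag} D. Zagier, \emph{The Rankin--Selberg method for automorphic functions which are not of rapid decay}, J. Fac. Sci. Univ. Tokyo \textbf{28} (1981).

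\end{thebibliography}

\end{document}
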